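\documentclass[12pt]{article}
\title{On groups of finite dp-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\acl}{\operatorname{acl}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dpr}{\operatorname{dp}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ww}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}
\maketitle

\begin{abstract}
We show that an infinite non-abelian definably simple group of finite
dp-rank either has finite Morley rank or carries, in a saturated model,
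a non-discrete Hausdorff group topology with a basis of definable
neighborhoods. In particular, the stable ones have finite Morley rank.
The main tool is a Steinhaus theorem for dp-rank, valid in every group
of finite dp-rank.
\end{abstract}

\section{Introduction}

Let $G$ be an infinite group, possibly with extra structure. An
\emph{ict-pattern of depth $r$} in a set $S \subseteq G$ consists of
formulas $\psi_1(x;y_1), \ldots, \psi_r(x;y_r)$, parameters $b_{ij}$
for $i \le r$ and $j < \omega$, and elements $a_\eta \in S$ for
$\eta \in \omega^r$, such that
\begin{equation}\label{eq:ict}
  G \models \psi_i(a_\eta; b_{ij}) \iff j = \eta_i .
\end{equation}
In a saturated model, the \emph{dp-rank} $\dpr(X)$ of a type-definable
set $X$ is the supremum of the depths of the patterns in $X$. Groups of
finite dp-rank include the groups of finite Morley rank. They also
include the groups definable in o-minimal structures, in $p$-adic
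fields, and in algebraically closed valued fields.

The classification of \emph{fields} of finite dp-rank begins with a
dichotomy due to Johnson \cite{IA}: such a field has finite Morley
rank, or else its definable sets give rise to a non-discrete Hausdorff
topology. Any extension of the Cherlin--Zilber program to finite
dp-rank faces the question of whether simple groups obey the same
dichotomy. We prove that they do.

\textbf{Throughout, $G$ is infinite, has finite dp-rank, and is a
monster model of its theory $T$.} Definability is with parameters, and
type-definability is over small sets. Say that a group topology on $G$
is \emph{definably based} if the identity has a neighborhood basis
consisting of definable sets. Say that $G$ is \emph{definably simple}
if it is non-abelian and has no definable normal subgroups other than
$1$ and $G$.

\begin{theorem}\label{thm:simple}
  Suppose $G$ is definably simple. Then exactly one of the following
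  holds:
  \begin{enumerate}
  \item $G$ has finite Morley rank.
  \item $G$ admits a definably based group topology which is Hausdorff
    and non-discrete.
  \end{enumerate}
  In the second case $G$ is unstable.
\end{theorem}

\begin{corollary}\label{cor:stable}
  A stable definably simple group of finite dp-rank has finite Morley
  rank.
\end{corollary}

So the stable part of the algebraicity problem for simple groups of
finite dp-rank is exactly the Cherlin--Zilber conjecture. Finite
dp-rank cannot be weakened to strong dependence here. If $K$ is a
differentially closed field of characteristic zero, then
$\mathrm{PSL}_2(K)$ with the full induced structure is simple and
$\omega$-stable, but has infinite Morley rank.

The topology comes from the following analogue of the theorem of
Steinhaus on difference sets.

\begin{theorem}\label{thm:steinhaus}
  Let $Y \subseteq G$ be type-definable, with
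  \[ \dpr(Y) = \dpr(YY^{-1}) = \dpr(Y^{-1}Y) = r \ge 1. \]
  Then $Y^{-1}Y$ contains a type-definable subgroup of dp-rank $r$.
\end{theorem}

\begin{theorem}\label{thm:canonical}
  The sets $X^{-1}X$, for $X$ definable with $\dpr(X) = \dpr(G)$, form
  a neighborhood basis of the identity for a non-discrete group
  topology on $G$. If the monster model $G$ is simple as an abstract
  group and does not have finite Morley rank, then this topology is
  Hausdorff.
\end{theorem}

There is also a dichotomy with no simplicity hypothesis. An infinite
type-definable set $X$ is \emph{minimal} if $X \cap D$ or
$X \setminus D$ is finite for every definable $D$.

\begin{theorem}\label{thm:general}
  At least one of the following holds:
  \begin{enumerate}
  \item $G$ has an infinite type-definable normal subgroup which is a
    product of finitely many conjugates of $X$ and $X^{-1}$, for some
    minimal type-definable set $X$.
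  \item $G$ admits a non-discrete definably based group topology in
    which the closure of the identity is small and consists of elements
    with finite conjugacy classes.
  \end{enumerate}
\end{theorem}

We do not prove that the groups in case 2 of Theorem~\ref{thm:simple}
are algebraic. Nor do we show that the neighborhoods can be taken from
a single definable family.

\subsection{Previous work on topologies and infinitesimals}

Johnson constructed a topology from difference sets for dp-minimal
fields \cite{dpm}, and later for fields of finite dp-rank \cite{IA}.
Both constructions use elimination of $\exists^\infty$. This is
available in fields of finite dp-rank, but it fails in the dp-minimal
group $(\Zz,+,<)$. The construction in finite rank also uses the action
of the multiplicative group. The field version of
Corollary~\ref{cor:stable} goes back to Halevi and Palac\'in \cite{HP},
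who showed that infinite stable fields of finite dp-rank are
algebraically closed. Johnson and Ye \cite{JY} have recently reached
the same conclusion for strongly stable fields.

For groups, topologies or infinitesimal subgroups have been constructed
in o-minimal structures by Pillay \cite{Pillay}, in various valued
fields by Halevi, Hasson, and Peterzil \cite{HHP}, and in t-minimal
theories by Johnson \cite{tmin}. In those settings the ambient
structure already has a topology. Theorem~\ref{thm:steinhaus} also
resembles Hrushovski's stabilizer theorem \cite{Hr}. That theorem
requires an ideal with the S1 property, which the sets of lower dp-rank
do not have: an ordered field contains infinitely many disjoint
translates of an interval.

Two parts of our proof adapt earlier arguments. The use of NIP in
Lemma~\ref{displace}, and the way the group property is deduced from
it, follow Johnson's treatment of sums of infinitesimals in
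\cite[\S3.1]{dpm}. Lemma~\ref{partition} is a version for ict-patterns
of an Erd\H{o}s--Rado argument of Bays, Ben-Neria, Kaplan, and Simon
\cite{BBKS}, who found infinite definable sets inside large externally
definable ones.

\subsection{Outline}

In \S\ref{sec:wide} we replace ``dp-rank $r$'' by a notion of largeness
that remembers the formulas in the pattern. This notion is
type-definable in families, and it survives the intersections we need.
We use it to prove Theorem~\ref{thm:steinhaus} in \S\ref{sec:inf}. In
\S\ref{sec:top} we attach a group topology to every infinite
type-definable set. In \S\ref{sec:closure} we take such a topology of
least rank and analyze the closure of the identity, which gives
Theorem~\ref{thm:general}. Simple groups are treated in
\S\ref{sec:simple}.

\section{Background material}

We write $x^g = g^{-1}xg$, and $X(M) = X \cap M$ for $M \preceq G$.

\subsection{Dp-rank}

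We use the following properties of dp-rank; see \cite{KOU} and
\cite[\S4.2]{Guide}. Here $X$ and $X'$ are non-empty and type-definableover $A$.
\begin{enumerate}
\item $\dpr(X) = 0$ if and only if $X$ is finite.
\item Definable maps do not increase dp-rank, and
  $\dpr(X \cup X') = \max(\dpr(X),\dpr(X'))$.
\item $\dpr(X)$ is the maximum of $\dpr(a/A)$ for $a \in X$.
\item $\dpr(X \times X') = \dpr(X) + \dpr(X')$.
\item $\dpr(ab/A) \le \dpr(a/Ab) + \dpr(b/A)$.
\item The theory $T$ is NIP.
\end{enumerate}

\begin{fact}[{\cite{KOU}; \cite[Proposition 4.17]{Guide}}]\label{rows}
  Suppose $\dpr(c/A) \le r$. Given finitely many sequences that are
  mutually indiscernible over $A$, one can discard at most $r$ of them
  so that the rest are mutually indiscernible over $Ac$.
\end{fact}

\subsection{Externally definable sets}

A subset of a small model $M \preceq G$ is \emph{externally definable}
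if it has the form $D \cap M$ with $D \subseteq G$ definable. We need
the following consequence of honest definitions.

\begin{fact}[{\cite{CS}; \cite[Remark 3.14]{Guide}}]\label{honest}
  If $S \subseteq M$ is externally definable, there is a formula
  $\theta(x;z)$ such that every finite $S_0 \subseteq S$ satisfies
  $S_0 \subseteq \theta(M;e) \subseteq S$ for some tuple $e$ from $M$.
\end{fact}

\subsection{Stable groups}

The following facts can be found in \cite{Poizat}. They are used only
in \S\ref{sec:simple}.

\begin{fact}\label{stable}
  Let $H$ be a saturated stable group.
  \begin{enumerate}
  \item Every type-definable subgroup of $H$ is an intersection of
    definable subgroups.
  \item (Baldwin--Saxl) The intersection of all the conjugates of a
    definable subgroup is the intersection of finitely many of them.
  \item If $H$ is superstable and has no proper definable subgroup of
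    finite index, then it has a unique generic type. Over any small
    set, this is the only type of maximal U-rank.
  \end{enumerate}
\end{fact}

\section{Wide sets}\label{sec:wide}

Fix $r \ge 1$ and a finite set $\Phi$ of formulas, each of the form
$\varphi(uxv;y)$, where $u,v,y$ are the parameter variables. Left and
right translates of an instance of such a formula are instances of the
same formula.

\begin{definition}
  A set $S \subseteq G$ is \emph{wide} if it contains an ict-pattern of
  depth $r$ whose formulas belong to $\Phi$.
\end{definition}

Wide type-definable sets have dp-rank at least $r$. Conversely, given
finitely many type-definable sets of dp-rank $r$, we can choose $\Phi$
so that all of them are wide.

\begin{observation}\label{closed}~
  \begin{enumerate}
  \item Left and right translates of wide sets are wide.
  \item A small directed intersection of wide type-definable sets is
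    wide.
  \item If $(X_b)$ is the family of fibers of a set that is
    type-definable over $A$, then $\{b : X_b \text{ is wide}\}$ is
    type-definable over $A$.
  \item If $X$ is wide and type-definable, and $D$ is definable, then
    $X \cap D$ or $X \setminus D$ is wide.
  \end{enumerate}
\end{observation}
\begin{proof}
  The first point follows from the form of $\Phi$. There are only
  finitely many choices of $\psi_1, \ldots, \psi_r \in \Phi$. For each
  choice, the existence of a pattern is expressed by the consistency of
  a partial type. This gives the second and third points, by
  compactness. For the last, the product Ramsey theorem gives
  arbitrarily large finite subpatterns on one side of $D$, and
  compactness finishes the proof.
\end{proof}

\subsection{Intersections}

The next lemma shows that passing to an intersection of translates
requires no new formulas.

\begin{lemma}\label{meet}
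  Let $X$ and $X'$ be wide and type-definable.
  \begin{enumerate}
  \item If $\dpr(X^{-1}X') \le r$, then
    $\{g \in G : X \cap X'g^{-1} \text{ is wide}\}$ is wide.
  \item If $\dpr(X(X')^{-1}) \le r$, then $X \cap cX'$ is wide for some
    $c \in G$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $A$ be a small set over which $X$ and $X'$ are type-definable.
  Take a pattern in $X$ with formulas $\psi_i$ and rows $(b_{ij})_j$,
  and a pattern in $X'$ with formulas $\psi'_i$ and rows $(b'_{ij})_j$.
  By Ramsey and compactness, we may assume that the $2r$ rows are
  indexed by $\Zz$ and mutually indiscernible over $A$. Let
  $a_\eta \in X$ and $a'_\zeta \in X'$ be the elements of the patterns.

  For the first statement, fix $\eta$ and $\zeta$, and put
  $g = a_\eta^{-1}a'_\zeta$. Then $\dpr(g/A) \le r$. By
  Fact~\ref{rows}, some $r$ of the rows are mutually indiscernible over
  $Ag$. Attach the formula $\psi_i(x;-)$ to the row $(b_{ij})_j$, and
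  the formula $\psi'_i(xg;-)$ to the row $(b'_{ij})_j$. The element
  $a_\eta$ lies in $X \cap X'g^{-1}$, and it satisfies exactly one
  instance from each row.

  The $r$ chosen rows can be shifted independently by automorphisms
  fixing $Ag$. These automorphisms preserve $X \cap X'g^{-1}$, so every
  path through the chosen rows is realized in that set. The instances
  of $\psi'_i(xg;-)$ are instances of $\psi'_i$, with $g$ absorbed into
  the parameters. Thus $X \cap X'g^{-1}$ is wide. As $\zeta$ varies
  with $\eta$ fixed, $g$ runs through a translate of the pattern
  $(a'_\zeta)$, which is a wide set.

  For the second statement, use $c = a_\eta(a'_\zeta)^{-1}$ and the
  formulas $\psi'_i(c^{-1}x;-)$ in the same way.
\end{proof}

\begin{corollary}\label{subgroups}
  Let $J$ and $J'$ be type-definable subgroups of an infinite
  type-definable group $I \le G$. If $J$, $J'$, and $I$ have the same
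  dp-rank, then so does $J \cap J'$.
\end{corollary}
\begin{proof}
  Take $r = \dpr(I)$, and choose $\Phi$ making $J$ and $J'$ wide. Some
  $J \cap cJ'$ is wide, and this set is a coset of $J \cap J'$.
\end{proof}

\subsection{Externally definable partitions}

Fix a small set $A$ and a cardinal $\mu \ge |A| + |T| + \beth_\omega$.
Let $M \supseteq A$ be a small $\mu^+$-saturated model. Call a set
\emph{$M$-presented} if it is type-definable over $A$ together with
finitely many elements of $M$. If $X$ is wide and $M$-presented, then
$X(M)$ is wide by saturation. In fact, $X(M)$ contains a pattern as in
\eqref{eq:ict} with $\omega$ replaced by $\beth_\omega$.

\begin{lemma}\label{partition}
  Let $X$ be wide and $M$-presented. Suppose that
  $X(M) \subseteq S_1 \cup \cdots \cup S_m$, where the
  $S_k \subseteq M$ are externally definable. Then there is a wide
  $M$-presented $Z \subseteq X$ such that $Z(M) \subseteq S_k$ for some
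  $k$.
\end{lemma}
\begin{proof}
  Let $\theta_k$ be given by Fact~\ref{honest} for $S_k$. By NIP, there
  is $d$ such that no $\theta_k$ shatters a set of $d$ elements. Put
  $n = rd + r$.

  Take a pattern $(a_\eta)$ in $X(M)$, with formulas from $\Phi$ and
  rows indexed by $\beth_\omega$. We will only use strictly increasing
  tuples $\eta$. By Erd\H{o}s--Rado, there are $k$ and
  $H \subseteq \beth_\omega$ of size $\beth_n^+$ such that
  $a_\eta \in S_k$ for all increasing $\eta$ from $H$. Write
  $\theta = \theta_k$.

  Let $s = (s_{ij} : 1 \le i \le r,\ 1 \le j \le d)$ be a tuple from
  $H$, increasing in the lexicographic order on $(i,j)$. Its
  \emph{grid} is the finite set of $\eta$ such that
  $\eta_i \in \{s_{i1}, \ldots, s_{id}\}$ for every $i$. Choose $e_s$
  in $M$ such that $\theta(M;e_s) \subseteq S_k$ and
  $\theta(a_\eta;e_s)$ holds for all $\eta$ in the grid.

  Color each $n$-element subset of $H$ by the truth values of
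  $\theta(a_\eta;e_s)$, for all increasing $\eta$ and $s$ taken from
  that subset. Erd\H{o}s--Rado gives a homogeneous set of order type
  $\omega_1$, which we identify with $\omega_1$. On this set, the truth
  value of $\theta(a_\eta;e_s)$ depends only on the order type of
  $(\eta,s)$.

  \begin{claim}
    $\theta(a_\eta;e_s)$ holds for some $\eta$ and $s$ from $\omega_1$
    having no entries in common.
  \end{claim}
  \begin{proof}
    Suppose not. For $1 \le j \le d$, define $\eta^j$ by
    $\eta^j_i = 2(di+j)$. Given $E \subseteq \{1,\ldots,d\}$, let
    $s_{ij} = \eta^j_i$ if $j \in E$, and $s_{ij} = \eta^j_i + 1$
    otherwise. If $j \in E$, then $\eta^j$ is in the grid of $s$. If
    $j \notin E$, then $\eta^j$ has no entry in common with $s$. So
    $\theta(a_{\eta^j};e_s)$ holds exactly when $j \in E$. This
    contradicts the choice of $d$.
  \end{proof}

  Take $\eta$ and $s$ as in the claim. Keeping the order type fixed, we
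  may assume that all their entries are limit ordinals. Then
  $(\eta + t, s)$ has the same order type for every $t \in \omega^r$.
  So the set $Z = X \cap \theta(G;e_s)$ contains the pattern
  $(a_{\eta+t})_{t \in \omega^r}$. It is wide and $M$-presented, and
  $Z(M) \subseteq S_k$.
\end{proof}

\section{The proof of Theorem~\ref{thm:steinhaus}}\label{sec:inf}

Let $Y$ be as in the theorem, type-definable over $A$. Choose $\Phi$ so
that $Y$ is wide, and choose $M$ as above. Let $\Ww$ be the collection
of wide $M$-presented subsets of $Y$. Put
\[
  \Delta(X) = \{g \in G : X \cap Xg^{-1} \text{ is wide}\},
  \qquad I = \bigcap_{X \in \Ww} \Delta(X).
\]
By Observation~\ref{closed}, $I$ is type-definable over $M$. Clearly
$1 \in I \subseteq Y^{-1}Y$.

\begin{lemma}\label{I-wide}
  The set $I$ is wide, and hence has dp-rank $r$.
\end{lemma}
\begin{proof}
  Each $\Delta(X)$ is wide by Lemma~\ref{meet}(1), so it suffices to
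  show that the intersection is directed. Let $X, X' \in \Ww$. By
  Lemma~\ref{meet}(2), $X \cap cX'$ is wide for some $c$. This is a
  type-definable condition on $c$, so by saturation we may take
  $c \in M$. Then $X \cap cX' \in \Ww$, and
  \[ \Delta(X \cap cX') \subseteq \Delta(X) \cap \Delta(cX')
     = \Delta(X) \cap \Delta(X'). \qedhere \]
\end{proof}

\begin{lemma}\label{displace}
  Let $\epsilon \in I$ and $Z \in \Ww$, and let $D \supseteq Z$ be
  $M$-definable. Then $z\epsilon \in D$ for some $z \in Z(M)$.
\end{lemma}
\begin{proof}
  Suppose not. We choose $\epsilon_0, \epsilon_1, \ldots \in M$ so that
  for every $k$ and every $w \subseteq \{0,\ldots,k-1\}$, the set
  \[ Z_{k,w} = \{z \in Z : \text{for all } i < k,\
     (z\epsilon_i \in D \iff i \in w)\} \]
  is wide. The formula $xy \in D$ will then have the independence
  property, a contradiction.

  The case $k = 0$ holds because $Z$ is wide. Suppose that
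  $\epsilon_0, \ldots, \epsilon_{k-1}$ have been chosen. Each $Z_{k,w}$
  belongs to $\Ww$. Choose a countable wide set
  $P_w \subseteq Z_{k,w}(M)$. The element $y = \epsilon$ satisfies the
  conditions
  \[ Z_{k,w} \cap Z_{k,w}\,y^{-1} \text{ is wide}, \qquad
     P_w\,y \cap D = \emptyset \]
  for every $w$. These conditions form a partial type over a subset of
  $M$ of size at most $\mu$. Let $\epsilon_k \in M$ realize it. Since
  $Z \subseteq D$, the first condition makes $Z_{k+1,w \cup \{k\}}$
  wide. The second gives $P_w \subseteq Z_{k+1,w}$, so that set is wide
  too.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:steinhaus})]
  It remains to show that $I$ is a group. Let $\epsilon, \delta \in I$
  and put $g = \epsilon^{-1}\delta$. Fix $X \in \Ww$. We must show that
  $X \cap Xg^{-1}$ is wide. By Observation~\ref{closed}(2), it is
  enough to show that $D \cap Dg^{-1}$ is wide for each $M$-definable
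  $D \supseteq X$.

  The model $M$ is covered by the three externally definable sets
  \[ \{x : x\epsilon \notin D\}, \qquad \{x : x\delta \notin D\},
     \qquad \{x : x\epsilon \in D \text{ and } x\delta \in D\}. \]
  By Lemma~\ref{partition}, one of them contains $Z(M)$ for some
  $Z \in \Ww$ with $Z \subseteq X$. Lemma~\ref{displace} rules out the
  first two. Therefore the wide set $Z(M)\epsilon$ is contained in
  $D \cap Dg^{-1}$.
\end{proof}

\section{Commensurated subgroups}\label{sec:top}

\begin{definition}
  An infinite type-definable subgroup $I \le G$ is
  \emph{commensurated} if $\dpr(I \cap I^g) = \dpr(I)$ for all
  $g \in G$. A \emph{full subgroup} of $I$ is a type-definable subgroup
  of the same dp-rank as $I$.
\end{definition}

For example, $G$ itself is commensurated.

\begin{proposition}\label{topology}
  Let $I$ be commensurated. The definable sets that contain a full
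  subgroup of $I$ form a neighborhood basis of the identity for a
  non-discrete group topology $\tau_I$ on $G$. The closure of the
  identity is the intersection of the full subgroups of $I$.
\end{proposition}
\begin{proof}
  Full subgroups are infinite, and they are closed under finite
  intersections by Corollary~\ref{subgroups}. Let $J$ be full and
  $U \supseteq J$ definable. Compactness gives a definable
  $V \supseteq J$ with $VV^{-1} \subseteq U$. For any $g$, the groups
  $J^g$ and $I \cap I^g$ are full in $I^g$. So $J^g \cap I$ is full in
  $I$, and it is contained in $U^g$. These are the axioms for a
  neighborhood basis in a topological group. The last statement holds
  because each $J$ is the intersection of its definable supersets.
\end{proof}

We call $\tau_G$ the \emph{canonical topology}. If $X$ is definable and
$\dpr(X) = \dpr(G)$, then $X^{-1}X$ is a neighborhood of the identity
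by Theorem~\ref{thm:steinhaus}. Conversely, suppose a definable set $U$
contains a full subgroup $J$ of $G$. By compactness,
$X^{-1}X \subseteq U$ for some definable $X \supseteq J$. This proves
the first statement of Theorem~\ref{thm:canonical}.

Next we produce commensurated subgroups from arbitrary infinite sets.
Let $M$ be any small model. An \emph{$M$-word in $X$} is a set of the
form
\[ (X^{\pm 1})^{g_1} \cdots (X^{\pm 1})^{g_k}, \qquad
   g_1, \ldots, g_k \in M. \]

\begin{proposition}\label{generation}
  If $X$ is infinite and type-definable over $M$, then some $M$-word in
  $X$ contains a commensurated subgroup of $G$.
\end{proposition}
\begin{proof}
  The words are type-definable over $M$. They are closed under
  products, inverses, and conjugation by $M$. Let $Y$ be a word of
  maximal dp-rank $r$. Then $YY^{-1}$ and $Y^{-1}Y$ also have dp-rank
  $r$. Theorem~\ref{thm:steinhaus} gives a type-definable subgroup
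  $I \subseteq Y^{-1}Y$ of dp-rank $r$. We show that $I$ is
  commensurated. Choose $\Phi$ so that $Y$ and $I$ are wide.

  \begin{claim}
    For every $g \in G$ there is $c \in G$ such that $Y \cap cYg$ is
    wide.
  \end{claim}
  \begin{proof}
    If $g \in M$, then $Y(Yg)^{-1} = Y(Y^{-1})^g g^{-1}$ is a translate
    of a word. It has dp-rank at most $r$, so Lemma~\ref{meet}(2)
    applies. The set of $g$ satisfying the claim is type-definable over
    $M$, by Observation~\ref{closed}(3) and compactness. Since
    $M \preceq G$, an $M$-definable set containing $M$ is all of $G$.
  \end{proof}

  If $Z \subseteq Y$ is wide and type-definable, then
  $ZI \subseteq YY^{-1}Y$ has dp-rank at most $r$. So $Z$ meets some
  left coset of $I$ in a wide set, by Lemma~\ref{meet}(2). Fix $g$,
  take $c$ from the claim, and apply this twice. We get $d, e \in G$
  such that
  \[ Z_1 = Y \cap cYg \cap dI \qquad \text{and} \qquad
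     Z_2 = c^{-1}Z_1g^{-1} \cap eI \]
  are wide. Now $Z_2^{-1}Z_2 \subseteq I \cap gIg^{-1}$, so this
  intersection has dp-rank $r$.
\end{proof}

\section{The closure of the identity}\label{sec:closure}

\subsection{Groups without proper full subgroups}

In this subsection, $N \le G$ is an infinite type-definable group with
no proper full subgroup. Let $r = \dpr(N)$, and let $p$ be the
collection of definable sets $D$ such that $\dpr(D \cap N) = r$.

\begin{lemma}\label{generic}
  The collection $p$ is a complete definable global type, concentrated
  on $N$. It is invariant under translation by $N$, and under
  conjugation by any element normalizing $N$.
\end{lemma}
\begin{proof}
  Suppose $X_1, X_2 \subseteq N$ are type-definable of dp-rank $r$. We
  claim that they intersect. By Lemma~\ref{meet}(1), with a suitable
  $\Phi$, there is $g$ such that $X = X_1 \cap X_2g^{-1}$ has dp-rank
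  $r$. Necessarily $g \in N$. By Theorem~\ref{thm:steinhaus}, $X^{-1}X$
  contains a full subgroup of $N$, and hence equals $N$. So $xg \in X$
  for some $x \in X$. This element $xg$ lies in $X_1 \cap X_2$.

  The definable sets outside $p$ form a proper ideal, and we have just
  seen that a set and its complement cannot both be in $p$. So $p$ is a
  complete type. It clearly concentrates on $N$ and has the stated
  invariance.

  Choose $\Phi$ so that $N$ is wide. By Observation~\ref{closed}(4),
  \[ D \in p \iff N \cap D \text{ is wide}, \qquad
     D \notin p \iff N \setminus D \text{ is wide}. \]
  Both conditions are type-definable in the parameters of $D$, so both
  are definable.
\end{proof}

Call a subset of $N$ \emph{negligible} if it is contained in a
definable set outside $p$.

\begin{lemma}\label{shrink}
  Suppose $N$ has no minimal type-definable subset. Let
  $X \subseteq N$ be infinite and type-definable, and let
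  $Z \subseteq N$ be negligible. Then $X'Z$ is negligible for some
  infinite type-definable $X' \subseteq X$.
\end{lemma}
\begin{proof}
  Enlarging $Z$, we may assume $Z = D \cap N$ with $D$ definable and
  $D \notin p$. Suppose the conclusion fails.

  \begin{claim}
    Let $X' \subseteq X$ be infinite and type-definable. There is a
    small set $B$ such that for every $a \models p|B$, both of the sets
    \[ \{x \in X' : x^{-1}a \in D\}, \qquad
       \{x \in X' : x^{-1}a \notin D\} \]
    are infinite.
  \end{claim}
  \begin{proof}
    As there are no minimal subsets, $X'$ contains pairwise disjoint
    infinite type-definable sets $X_0, X_1, \ldots$. Choose
    $x_j \in X_j$. Let $B$ contain the $x_j$ and the parameters of $N$,
    $D$, and the $X_j$. Let $a \models p|B$.

    The set $X_jZ$ is type-definable over $B$ and is not negligible. So
    all its $B$-definable supersets are in $p$, and $a \in X_jZ$. Thus
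    every $X_j$ meets the first set. On the other hand, $x_jD \notin p$
    by translation invariance. So every $x_j$ lies in the second set.
  \end{proof}

  Given finitely many infinite type-definable subsets of $X$, the claim
  provides one element $a$ which splits each of them into two infinite
  pieces. Repeating this, we find $a_0, a_1, \ldots$ such that every
  finite boolean combination of the form
  $\bigwedge_{i<k} \pm (x^{-1}a_i \in D)$ is satisfied in $X$. This
  contradicts NIP.
\end{proof}

\begin{proposition}\label{minimal}
  Suppose $N$ is normal in $G$ and has no minimal type-definable
  subset. Then there are a small model $M$ and an infinite
  $X \subseteq N$, type-definable over $M$, such that every $M$-word in
  $X$ is negligible.
\end{proposition}
\begin{proof}
  First fix $g_1, \ldots, g_k \in G$ and a choice of signs. Any
  infinite type-definable $X \subseteq N$ has an infinite
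  type-definable subset $X'$ for which
  $((X')^{\pm 1})^{g_1} \cdots ((X')^{\pm 1})^{g_k}$ is negligible.
  This follows by induction on $k$, starting from the negligible set
  $\{1\}$. In the inductive step, first shrink $X$ so that the product
  $Z$ of the last $k-1$ factors is negligible. Then apply
  Lemma~\ref{shrink} to $(X^{\pm 1})^{g_1}$ and $Z$. Further shrinking
  keeps negligible words negligible.

  A small decreasing chain of infinite type-definable sets has infinite
  intersection. So for any small model $M_0$, we can shrink $X$ until
  all its $M_0$-words are negligible. Starting from $X_0 = N$, we
  obtain small models $M_0 \preceq M_1 \preceq \cdots$ and infinite
  sets $X_0 \supseteq X_1 \supseteq \cdots$ such that $X_i$ is
  type-definable over $M_i$, and all $M_i$-words in $X_{i+1}$ are
  negligible. Take $M = \bigcup_i M_i$ and $X = \bigcap_i X_i$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:general}}

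We prove a slightly more precise statement.

\begin{proposition}\label{precise}
  Let $I$ be a commensurated subgroup of least possible dp-rank, and
  let $N$ be the closure of the identity in $\tau_I$. Then one of the
  following holds:
  \begin{enumerate}
  \item $N$ is an infinite type-definable normal subgroup with no
    proper full subgroup, and $N$ is equal to a word in a minimal
    type-definable set.
  \item $N$ is small, and its elements have finite conjugacy classes.
  \end{enumerate}
\end{proposition}
\begin{proof}
  The group $N$ is normal. If $I$ is type-definable over $A$, then $N$
  is $\Aut(G/A)$-invariant. Suppose first that $N \subseteq \acl(A)$.
  The conjugacy class of an element of $N$ is then definable and small,
  hence finite. This is case 2.

  Otherwise $N$ contains all the realizations of a non-algebraic type
  over $A$. In particular it has infinite type-definable subsets. Let
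  $X \subseteq N$ be any such subset, and let $M$ be any small model
  over which $X$ is type-definable. By Proposition~\ref{generation},
  there are a commensurated subgroup $I'$ and an $M$-word $W$ in $X$
  with
  \[ I' \subseteq W \subseteq N \subseteq I. \]
  The choice of $I$ forces $\dpr(I') = \dpr(I)$. So $I'$ is a full
  subgroup of $I$, and $N \subseteq I'$ by
  Proposition~\ref{topology}. Therefore
  \begin{equation}\label{eq:word}
    I' = W = N.
  \end{equation}
  In particular $N$ is type-definable and full in $I$. Since it lies in
  every full subgroup of $I$, it has no proper full subgroup.

  As $N$ is not negligible, \eqref{eq:word} shows that the conclusion
  of Proposition~\ref{minimal} is false. Consequently $N$ contains a
  minimal type-definable set $X$. Applying \eqref{eq:word} to this $X$
  gives case 1.
\end{proof}

\section{Simple groups}\label{sec:simple}

A definably simple $G$ has trivial center. It has no proper definable
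subgroup of finite index, since the normal core of such a subgroup is
definable. So every non-trivial conjugacy class is infinite.

\subsection{The stable case}

\begin{lemma}\label{finite-MR}
  If $G$ is definably simple and case 1 of Proposition~\ref{precise}
  holds, then $G$ has finite Morley rank.
\end{lemma}
\begin{proof}
  We first show that $N = G$. Let $p$ be the type from
  Lemma~\ref{generic}. For a formula $\varphi(x;y)$, let $G_\varphi$ be
  the set of $g \in G$ such that
  \[ \varphi(ugxv;b) \in p \iff \varphi(uxv;b) \in p
     \qquad \text{for all } u, v, b. \]
  This is a subgroup containing $N$. It is definable because $p$ is
  definable, and normal because $p$ is invariant under conjugation.
  Hence $G_\varphi = G$ for all $\varphi$. So $gp = p$ for all
  $g \in G$. As $p$ concentrates on $N$, this gives $N = G$.

  Thus $G$ is a word of some length $k$ in a minimal set $X$, with
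  everything defined over a small model $B$. Over any small
  $C \supseteq B$, the set $X$ has exactly one non-algebraic type. So
  $X^k$ has at most $|C| + |T|$ types over $C$, and the same is true of
  $G$. Therefore $T$ is superstable. The non-algebraic type $q$ of $X$
  has U-rank 1, and $G$ has finite U-rank $m \ge 1$ by the Lascar
  inequalities.

  Let $a$ be generic over $B$, and choose a finite tuple from $X$ over
  which $a$ is $B$-definable. Add to $B$ a maximal subtuple that is
  independent from $a$ over $B$. Then $a$ is still generic. Each
  remaining entry forks with $a$, and so lies in $\acl(Ba)$. It follows
  that $a$ is interalgebraic over $B$ with a Morley sequence
  $x_1, \ldots, x_m$ in $q$. Choose a $B$-formula $\psi(z;\bar x)$ true
  of $(a;x_1,\ldots,x_m)$, and $\ell < \omega$, such that $\psi$ has at
  most $\ell$ solutions in $z$ for each $\bar x$, and at most $\ell$
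  solutions in $\bar x$ for each $z$.

  Let $D$ be the set of $x$ such that
  $\exists z\, \psi(z;x,y_2,\ldots,y_m)$ holds when $y_2,\ldots,y_m$ is
  a Morley sequence in $q$ over $Bx$. By stability $D$ is
  $B$-definable. It contains $x_1$, so $X \setminus D$ is finite.

  \begin{claim}
    $D$ has Morley rank 1.
  \end{claim}
  \begin{proof}
    Otherwise $D$ contains disjoint infinite sets
    $D_0, \ldots, D_\ell$, definable over some small
    $B' \supseteq B$. Fix $j$. Take $x \in D_j \setminus \acl(B')$, a
    Morley sequence $y_2, \ldots, y_m$ in $q$ over $B'x$, and $z$
    satisfying $\psi(z;x,y_2,\ldots,y_m)$. Then $z$ has U-rank at least
    $m$ over $B'$. By Fact~\ref{stable}(3), $z$ realizes the unique
    generic type. That type therefore contains the formula
    \[ \exists \bar x\, (\psi(z;\bar x) \wedge x_1 \in D_j) \]
    for every $j \le \ell$. This gives $\ell + 1$ solutions $\bar x$
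    for a single $z$, which is impossible.
  \end{proof}

  The set $D' = D \cup X$ is definable of Morley rank 1, and $G$ is a
  definable image of $(D')^k$. So $G$ has finite Morley rank.
\end{proof}

\begin{lemma}\label{unstable}
  If $G$ is definably simple and admits a non-discrete Hausdorff
  definably based group topology, then $G$ is unstable.
\end{lemma}
\begin{proof}
  Suppose $G$ is stable. Choose definable neighborhoods of the identity
  $U_0, U_1, \ldots$ with $U_0 \ne G$ and
  $U_{i+1}U_{i+1}^{-1} \subseteq U_i$. Their intersection is a
  type-definable subgroup. By Fact~\ref{stable}(1) and compactness, it
  lies in a definable subgroup $H \subseteq U_0$. By compactness again,
  $H$ contains some $U_i$, so $H$ is open. By Fact~\ref{stable}(2), the
  normal core of $H$ is definable and open. It is proper, and it is
  non-trivial because the topology is not discrete. This contradicts
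  definable simplicity.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:simple} and
  \ref{thm:canonical}}

\begin{proof}[Proof (of Theorem~\ref{thm:simple})]
  Apply Proposition~\ref{precise}. In case 1, $G$ has finite Morley
  rank by Lemma~\ref{finite-MR}. In case 2, $N$ is trivial, because
  non-trivial conjugacy classes are infinite. Then $\tau_I$ is
  Hausdorff. Lemma~\ref{unstable} gives the last statement of the
  theorem, and shows that the two alternatives are exclusive.
\end{proof}

Corollary~\ref{cor:stable} follows at once.

\begin{proof}[Proof (of Theorem~\ref{thm:canonical})]
  The first statement was proved in \S\ref{sec:top}. Suppose that $G$
  is abstractly simple and not of finite Morley rank. Being infinite,
  it is non-abelian. By the preceding proof, there is a commensurated
  subgroup $I$ such that $\tau_I$ is Hausdorff. Let $I$ be
  type-definable over $A$, and put $n = \dpr(G)$.

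  Suppose the canonical topology is not Hausdorff. The closure of the
  identity is normal, so it is all of $G$. This means that $G$ has no
  proper full subgroup. By Lemma~\ref{generic}, the definable sets of
  dp-rank $n$ form a translation-invariant global type $p$. Put
  \[ J = \{x \in G : x^h \in I \text{ for } h \models p|Ax\}. \]
  This is a subgroup of $G$. It is normal, because $(x^g)^h = x^{gh}$
  and $p$ is translation-invariant.

  We claim that $J$ is non-trivial. Let $M$ be a small
  $\aleph_1$-saturated model. Any finite intersection of conjugates of
  $I$ is a neighborhood-defining group for $\tau_I$, in the sense that
  it contains a full subgroup of $I$, and so is infinite. By
  compactness, there is $x \ne 1$ such that $x^h \in I$ for all
  $h \in M$. Let $U \supseteq I$ be definable. The set
  $\{h : x^h \in U\}$ contains $M$, and hence contains an ict-pattern
  of depth $n$. So it belongs to $p$. This shows that $x \in J$.

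  By simplicity, $J = G$. Choose $(x,h) \in G^2$ of dp-rank $2n$ over
  $A$. Subadditivity gives
  \[ \dpr(h/Ax) = \dpr(x/Ah) = n. \]
  The first equality to $n$ shows that $h \models p|Ax$, so
  $x^h \in I$. The second shows that $\dpr(x^h/Ah) = n$. Thus $I$ is a
  full subgroup of $G$, and so $I = G$. But then $\tau_I$ is the
  canonical topology, a contradiction.
\end{proof}

\end{document}
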